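# The sharp number of translates in the Freiman–Bilu theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite $A\subset\mathbb Z$ with $|A+A|\le 2^d|A|$ is covered by $(\log d)^{O(d)}$ translates of a generalised arithmetic progression (GAP) of rank $d$ and size $O_d(|A|)$. No non-degeneracy assumption is needed. The bound is optimal up to the constant in the exponent, so the bound $e^{O(d)}$ conjectured by van Hintum and Keevash is false. We also determine the trade-off between dimension and number of translates.

## 1. Introduction

Let $A$ be a finite non-empty subset of a torsion-free abelian group with $|A+A|\le 2^d|A|$. The Freiman–Bilu theorem says that $A$ is covered by boundedly many translates of a progression of rank essentially $d$. The best quantitative results we know of are these.

* Green and Tao [GT] obtain rank at most $d+\varepsilon$ and size at most $|A|$, with $\exp(O(8^dd^3))\,\varepsilon^{-O(2^d)}$ translates.
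* Van Hintum and Keevash [HK] obtain rank $d$ and size $O_d(|A|)$ with $2^d\exp O(9^j)$ translates. They assume that $A$ is not efficiently covered by boundedly many translates of a GAP of rank $d-j$. This gives $O(2^d)$ for non-degenerate sets, but is doubly exponential in general. The first conjecture in their final section asserts that $e^{O(d)}$ translates of a convex $d$-progression always suffice.
* Fewer translates are known to suffice if the sharp rank is given up. The weak polynomial Freiman–Ruzsa theorem of Gowers, Green, Manners and Tao [GGMT] gives $e^{O(d)}$ translates of a subspace of dimension $O(d)$. Raghavan [Ra] obtains $d^{O(d)}$ translates of a convex progression of rank $O(d\log d)$ and size $d^{O(d)}|A|$.

**Theorem 1.** Let $d\ge3$ be real and let $A\subset\mathbb R^n$ be finite with $|A+A|\le2^d|A|$.

(a) For $1/d\le\eta\le1/2$, the set $A$ is covered by $\eta^{-O(d)}$ translates of a subspace of dimension at most $(1+\eta)d$.

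(b) For $0<\varepsilon\le1$, it is covered by $(\log d)^{O_\varepsilon(d)}$ translates of a subspace of dimension at most $d+\varepsilon$.

**Theorem 2.** Let $d$ be large and $8\log\log d/\log d\le\eta\le1/200$. There is a finite $A\subset\mathbb Z^n$ with $|A+A|<2^d|A|$ such that every affine subspace of dimension at most $(1+\eta)d$ contains at most $(200\eta)^{d/2}|A|$ points of $A$.

So for large $d$ and $0\le\eta\le1/400$, the worst-case number of translates needed in dimension $(1+\eta)d+1$ is
$$\min(1/\eta,\ \log d)^{\Theta(d)}.$$

A *convex $d$-progression* is a translate of $\phi(C\cap\mathbb Z^d)$, where $\phi$ is a homomorphism and $C$ is convex, not necessarily symmetric.

**Corollary 3.** Let $d\ge3$ be an integer and $0<\varepsilon\le1$.

(a) A finite subset $A$ of a torsion-free abelian group with $|A+A|\le(2-\varepsilon)2^d|A|$ is covered by $(\log d)^{O_\varepsilon(d)}$ translates of a proper GAP of rank at most $d$ and size $O_d(|A|)$.

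(b) For large $d$ and every $M$, there is $A\subset\mathbb Z$ with $|A+A|<2^d|A|$ that cannot be covered by fewer than $(\log d)^{(1/2-o(1))d}$ convex $d$-progressions of size at most $M|A|$. The $o(1)$ does not depend on $M$.

Part (a) removes the non-degeneracy assumption from the covering theorem of [HK]. Part (b) shows that the resulting bound is optimal, and disproves their conjecture in its integer case. We make no claim about the constant in $O_d(|A|)$, so these results do not decide the polynomial Freiman–Ruzsa conjecture.

One ingredient is a discrete entropy power inequality. Logarithms are natural, and $\theta=\frac12\log2$. For independent $X_1,X_2$ put
$$\sigma(X_1,X_2)=H(X_1+X_2)-\tfrac12H(X_1)-\tfrac12H(X_2).$$
Write $X/V$ for $X$ modulo a subspace $V$.

**Theorem 4.** Let $X_1,X_2$ be independent and finitely supported in $\mathbb R^n$, let $\sigma=\sigma(X_1,X_2)$, and let $0<\eta\le1/2$. There is a subspace $V$ with
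$$\theta\dim V\le(1+\eta)\sigma,\qquad H(X_1/V)+H(X_2/V)=O(\sigma\log(1/\eta)).$$

This extends Tao's inequality $H(X+X')\ge H(X)+\theta-o(1)$ [Ta] to all dimensions, without the log-concavity assumed in [QS].

**Method.** Half of the quantity $d\log2$ comes from Eldan's stochastic localisation [El], in §3. The other half comes from Theorem 4, proved in §4. These sections give Theorem 1(a) without using the theorem of [GGMT], although we borrow its device of minimising a penalised entropy functional. Conditional covariances were used to study the continuous entropy power inequality in [EM]. Sections 5 and 6 prove Theorem 1(b); one step adapts an argument of [Ra]. For Theorem 2 we use random lattices and the reverse Minkowski theorem, as Lovett and Regev [LR] did for a different counterexample.

## 2. Preliminaries

In §§2–6, $A$ is as in Theorem 1 and $K=2^d$. We identify random variables with their laws and write $\sigma(p)=\sigma(p,p)$. A bar denotes an average over $i=1,2$. Since $H(X_1+X_2)\ge H(X_i)$,
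$$\sigma(X_1,X_2)\ge\tfrac12|H(X_1)-H(X_2)|.\tag{1}$$
For a homomorphism $\pi$, the chain rule gives the fibring inequality [GGMT]
$$\sigma(X_1,X_2)\ge\sigma(\pi X_1,\pi X_2)+\sigma(X_1|\pi X_1,\ X_2|\pi X_2).\tag{2}$$
The last term is the average of $\sigma$ over independent pairs of conditional laws.

For a law $p$ on $A$, let $\dim p$ be the affine dimension of its support, and let $\ell(p)=\log|A|-H(p)$. Some coset of $V$ contains at least $e^{H(p)-H(p/V)}$ points of $A$. Adding these points to one representative of each element of $A/V$ gives distinct sums. Hence
$$\log|A/V|\le\log K+\ell(p)+H(p/V).\tag{3}$$

Define the weighted doubling
$$\mathcal K(p)=\sum_zh_p(z),\qquad h_p(z)=\max_{x+y=2z}\sqrt{p(x)p(y)}.$$
The uniform law on $A$ has $\mathcal K\le K$. For any coupling $(X,Y)$ of $p$ with itself, Gibbs' inequality for $(X+Y)/2$ with weight $h_p$ gives
$$H(X+Y)\le H(p)+\log\mathcal K(p).\tag{4}$$
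The variable $W=\log(\max p/p(X))\ge0$ satisfies $\mathbb Ee^{W/2}\le\mathcal K(p)$. Jensen's inequality for $\log t$ and for $(1+\log t)^2$ on $t\ge1$ therefore gives
$$\log(|A|\max p)\le\ell(p)+2\log\mathcal K(p),\qquad \operatorname{Var}\log p(X)\le(2\log\mathcal K(p)+2)^2.\tag{5}$$

## 3. Stochastic localisation

**Proposition 5.** Let $0<\gamma\le1$ and $T\ge1$. There is a random law $p$ on $A$ with
$$\mathbb E\,\mathcal K(p)\le(1+\gamma)K,\qquad\mathbb E[\sigma(p)+\theta\dim p]\le2\theta d+\gamma+O_\gamma(de^{-T}),$$
such that $\log(|A|\max p)=O_\gamma(T(d+T))$ with probability at least $1-2e^{-T}$.

*Proof.* **The process.** Start from any law $p_0$ on $A$. Let $\mu_t$ and $C_t$ be the mean and covariance of $p_t$, and let $D_t=\dim p_t$. With $B$ a standard Brownian motion, and using the pseudo-inverse, solve
$$dp_t(x)=p_t(x)\langle\zeta_t(x),dB_t\rangle,\qquad\zeta_t(x)=C_t^{-1/2}(x-\mu_t).$$
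The coefficients are smooth on each open face of the simplex of laws. They are bounded because $p_t(x)|\zeta_t(x)|^2\le1$. So a solution exists until it leaves its face, and has a limit at that time. We then restart it in the smaller face. This happens fewer than $|A|$ times, and $D_t$ is non-increasing.

By Itô's formula, $d\mu_t=C_t^{1/2}dB_t$, the process $e^tC_t$ is a martingale, and
$$dH(p_t)=-\tfrac12D_t\,dt+dM_t,\qquad d\langle M\rangle_t\le\operatorname{Var}_{p_t}(\log p_t)\,dt,\tag{6}$$
where $M$ is a martingale. The last bound is Bessel's inequality.

Let $h_0=h_{p_0}$ and $dh_t(z)=h_t(z)\langle\zeta_t(z),dB_t\rangle$. Between restarts, $h_t(z)$ is a non-negative local martingale. So it has a limit at each restart and is a supermartingale. Between restarts, $p_t$ and $h_t$ are multiplied by the same factor
$$\exp\Big(\int\langle\zeta_t(z),dB_t\rangle-\frac12\int|\zeta_t(z)|^2dt\Big),$$
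which is log-concave in $z$. Thus $h_t\ge h_{p_t}$. In particular $\mathcal K(p_t)$ is dominated by a non-negative supermartingale starting at $\mathcal K(p_0)$.

**The main inequality.** Given the Brownian history $\mathcal F_T$, sample $X,Y$ independently from $p_T$. Let $q_t$ be the law of $(X+Y)/2$ given $\mathcal F_t$. It has mean $\mu_t$ and covariance
$$C_t-\tfrac12\mathbb E[C_T\mid\mathcal F_t]=(1-\tfrac12e^{t-T})C_t.$$
By martingale representation, $dq_t(z)=\langle\xi_t(z),dB_t\rangle$. Comparing total masses and means gives $\sum_z(z-\mu_t)\xi_t(z)^{\mathsf T}=C_t^{1/2}$. By Cauchy–Schwarz,
$$D_t^2=\Big(\sum_z\langle\zeta_t(z),\xi_t(z)\rangle\Big)^2\le(1-\tfrac12e^{t-T})D_t\sum_z\frac{|\xi_t(z)|^2}{q_t(z)}.$$
Itô's formula for $(q+\delta)\log(q+\delta)$, with $\delta\downarrow0$, gives
$$H(q_0)-\mathbb EH(q_T)=\frac12\mathbb E\int_0^T\sum_z\frac{|\xi_t(z)|^2}{q_t(z)}\,dt.$$
Here $0/0=0$, and $\xi_t(z)=0$ almost everywhere on $\{q_t(z)=0\}$. Since $H(q_T)=H(p_T)+\sigma(p_T)$, we deduce from (4) and (6) that
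$$\log\mathcal K(p_0)\ge\mathbb E\sigma(p_T)+\frac12\int_0^T\frac{\mathbb ED_t}{2e^{T-t}-1}\,dt.\tag{7}$$

**Two runs.** First run the process for time $1$ from the uniform law. By (6) and (7), $\mathbb E[D_1+\ell(p_1)]=O(d)$. Also $\mathcal K(p_1)\le(1+\gamma)K$ with probability at least $\gamma/2$. So some outcome satisfies this bound and has $D_1+\ell(p_1)=O_\gamma(d)$.

Run the process afresh from that outcome for time $T$, and let $p=p_T$. The bound on $\mathbb E\mathcal K(p)$ is immediate. The second bound follows from (7), since $\int_0^T(2e^t-1)^{-1}dt=\log(2-e^{-T})$.

Finally, $\sup_t\mathcal K(p_t)\le2Ke^T$ with probability at least $1-e^{-T}$. On this event, (5) and (6) give $\langle M\rangle_T\le v^2T$ with $v=O(d+T)$. The exponential martingale inequality gives
$$\mathbb P(M_T\le-2vT,\ \langle M\rangle_T\le v^2T)\le e^{-2T}.$$
The last assertion now follows from (6) and (5). ∎

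**Corollary 6.** For $1/d\le\tau\le1/2$ there is a law $p$ on $A$ with $\log(|A|\max p)=O(d\log(1/\tau))$ such that either $\dim p\le d$ or $\sigma(p)\le(1+\tau/3)\theta d$.

*Proof.* Take $\gamma=1/100$ and $T=\log(c/\tau)$, with $c$ a large constant. The variable $\sigma(p)+\theta\dim p$ is non-negative. So its mean on the likely event of Proposition 5 is at most $2\theta d+\tau\theta d/3$. ∎

## 4. The discrete entropy power inequality

### Gaussian channels

A *channel* $Q$ is a subspace $V$, of dimension $m$, together with a positive semidefinite operator on $V$, also written $Q$. Its output on a finitely supported input $X$ is
$$O_Q=(X/V,\ LX+G),\qquad L=Q^{1/2}\Pi_V,$$
where $\Pi_V$ is the orthogonal projection and $G$ is an independent standard Gaussian in $V$. The channels $tQ$ and $Q+E$, for $E\succeq0$ on $V$, have the same subspace. Observing $O_{Q+E}$ is equivalent to observing $O_Q$ and $O_E$ with independent noises. The trivial channel $0$ has $V=\mathbb R^n$ and zero operator.

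Regard $Q$ as a quadratic form equal to $+\infty$ off $V$. Channels are sequentially compact under pointwise convergence. Indeed, pass to a subsequence for which the subspace $\{x:\limsup Q_k(x)<\infty\}$ has maximal dimension. Then $Q_k\to\infty$ off this subspace, and a further subsequence converges on it.

For $X\sim p$, Bayes' formula gives
$$H(X|O_Q)=\sum_xp(x)\,\mathbb E\log\sum_{y\in x+V}\frac{p(y)}{p(x)}e^{\langle L(y-x),G\rangle-Q(y-x)/2}.$$
This depends only on the values of $Q$ on differences of support points. It is also continuous in $Q$. To see this, note that terms with $Q_k(y-x)\to\infty$ tend to zero in probability, while the others converge jointly in law. The inner sum is at least $1$ and has bounded mean, so its logarithm is uniformly integrable.

Now allow finite side information $\Omega$, with $(X,\Omega)$ independent of $G$. Put
$$C(Q)=\mathbb E\operatorname{Cov}(X\mid\Omega,O_Q),\qquad r(Q)=m-\operatorname{tr}(QC(Q)).$$
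The operator $C(Q)$ acts on $V$ and decreases as $Q$ increases. The I-MMSE formula [GSV] states that
$$\frac d{dt}H(X\mid\Omega,O_{Q+tE})=-\tfrac12\operatorname{tr}\big(E\,C(Q+tE)\big).\tag{8}$$
Since $LC(Q)L^{\mathsf T}=\mathbb E\operatorname{Cov}(G\mid\Omega,O_Q)\preceq I$, we have $r(Q)=\mathbb E|\mathbb E[G\mid\Omega,O_Q]|^2$.

For $0<t\le1$, realise $O_{tQ}$ as a degradation of $O_Q$, with noise $G_t=\sqrt t\,G+\sqrt{1-t}\,G'$. Then $\sqrt t\,\mathbb E[G_t\mid\Omega,O_{tQ}]=\mathbb E[G\mid\Omega,O_{tQ}]$, so $r(tQ)\le r(Q)/t$. Integrating (8) gives
$$\frac m2\log\frac1t-\frac{r(Q)}2\Big(\frac1t-1\Big)\le H(X|\Omega,O_{tQ})-H(X|\Omega,O_Q)\le\frac m2\log\frac1t.\tag{9}$$

### Sums

Fix independent $X_1,X_2$, and put $S=X_1+X_2$ and $\sigma=\sigma(X_1,X_2)$. We use two sets of notation.

* $u(Q),C(Q),r(Q)$ are the conditional entropy and the two quantities above for the input $X_i$ with no side information, averaged over $i$.
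* $v(Q),\tilde C(Q),\tilde r(Q)$ are the same for the input $X_1$ with side information $S$.

Given $S$, observing $X_1$ is equivalent to observing $X_2$. Hence $v\le u$.

**Lemma 7.** Let $0\le\rho<1$, $\kappa=2/(1+\rho)$ and $C=C(Q)$. Then
$$\kappa\,\tilde C(\kappa Q)\preceq C-\frac{\rho(1-\rho)}{1+\rho}(C-CQC).$$

*Proof.* Let $O_i$ be the output of $Q$ on $X_i$, where the noises satisfy $\mathbb EG_1G_2^{\mathsf T}=-\rho I$. Given $S$, the pair $(O_1,O_2)$ is equivalent to
$$\big(X_1/V,\ LX_1+\tfrac12(G_1-G_2)\big)$$
together with the independent variable $G_1+G_2$. So it is equivalent to the channel $\kappa Q$.

Put $Y_i=X_i-\mathbb E[X_i|O_i]$, with covariance $C_i$. Then $X_1-\frac12(Y_1-Y_2)$ is a function of $(S,O_1,O_2)$. Therefore $\tilde C(\kappa Q)\preceq\frac14\operatorname{Cov}(Y_1-Y_2)$.

Fix $w\in V$ and let $f_i(G_i)=\mathbb E[\langle w,Y_i\rangle|G_i]$. This has mean zero and second moment at most $w^{\mathsf T}C_iw$. Since $Y_i$ is orthogonal to $LX_i+G_i$, we have $\mathbb Ef_i(G_i)G_i=-\beta_i$, where $\beta_i=LC_iw$. In the Hermite expansion of $\mathbb Ef_1(G_1)f_2(G_2)$, degree $k$ carries the factor $(-\rho)^k$. Hence
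$$-\mathbb E\langle w,Y_1\rangle\langle w,Y_2\rangle=-\mathbb Ef_1f_2\le\rho\langle\beta_1,\beta_2\rangle+\frac{\rho^2}2\sum_i\big(w^{\mathsf T}C_iw-|\beta_i|^2\big).$$
The number $w^{\mathsf T}CQCw=|\frac12(\beta_1+\beta_2)|^2$ is at least $\langle\beta_1,\beta_2\rangle$ and at most $\frac12\sum|\beta_i|^2$. Thus
$$2\tilde C(\kappa Q)\preceq C+\rho\,CQC+\rho^2(C-CQC).$$
Divide by $1+\rho$. ∎

Let $F(Q)=u(Q)-v(2Q)$. By the chain rule, $F(Q)=\sigma(X_1|O_1,X_2|O_2)$ for outputs $O_1,O_2$ with independent noises. By (8) and Lemma 7 with $\rho=0$, the function $F(tQ)$ is non-increasing in $t$. Hence
$$F(Q)\le\sigma\tag{10}$$
when $V=\mathbb R^n$. By continuity, (10) holds for all channels.

Now define
$$\Phi(Q)=u(Q)-v(\tfrac43Q),\quad r^*=\tilde r(\tfrac43Q),\quad a=\tfrac12\log\tfrac32,\quad b=\tfrac12\log\tfrac43.$$
Then $a+b=\theta$ and $0\le\Phi\le F\le\sigma$. We have $\Phi(Q)\ge v(Q)-v(\frac43Q)$ and $\Phi(Q)=F(\frac23Q)-(u(\frac23Q)-u(Q))$. So (9) and (10) give
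$$bm-r^*/6\le\Phi(Q)\le\sigma-am+r/4.\tag{11}$$

Call a function $J\ge0$ on channels a *cost* if it is continuous, depends only on the values of $Q$ on differences within each of the two supports, and satisfies
$$J(0)=0,\qquad J(Q+E)-J(Q)\le\tfrac12\operatorname{tr}(EC(Q)).$$

**Lemma 8.** Let $J$ be a cost and let $m_0,\gamma,\Lambda>0$. There is a channel $Q$ with $m\le13\sigma$ such that, for every channel $Q'$,
$$J(Q)+12\Phi(Q)\le J(Q')+12\Phi(Q')+26\Lambda\Big(\frac{(\sigma-\theta m_0)_+}\gamma+2\log\big(1+\frac\sigma\gamma\big)\Big).\tag{12}$$
Moreover, if $m\ge m_0$ and the upper right derivative of $J(tQ)$ at $t=1$ is at most $\Lambda$, then $r\le r^*\le2\gamma$.

*Proof.* Let $\mathcal I=[bm_0,\ bm_0+(\sigma-\theta m_0)_+]$, and choose $\psi$ with
$$\psi'(x)=12+\frac{26\Lambda}{\gamma+\operatorname{dist}(x,\mathcal I)}.$$
Let $Q$ minimise $J+\psi(\Phi)$. Integrating $\psi'-12$ over $[0,\sigma]$ gives (12).

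We may replace $V$ by the span of the support differences that it contains. The posteriors have full support within the observed cosets, so $C=C(Q)$ is then positive definite on $V$. Put
$$\Gamma=C^{1/2}QC^{1/2}\preceq I,\qquad N=C-\tfrac43\tilde C(\tfrac43Q).$$
The derivative of $\Phi$ in a direction $E\succeq0$ is $-\frac12\operatorname{tr}(EN)$. Minimality therefore gives $N\preceq C/12$. Lemma 7 with $\rho=1/2$ gives $N\succeq(C-CQC)/6$. Hence $\Gamma\succeq I/2$ and $r\le m/2$. By (11), $(a-\frac18)m\le\sigma$, so $m\le13\sigma$.

Next,
$$r^*-r=\operatorname{tr}(QN)\ge\tfrac16\operatorname{tr}(\Gamma-\Gamma^2)\ge r/12.$$
Under the derivative hypothesis, minimality in the direction $E=Q$ gives
$$r^*\le13\operatorname{tr}(QN)\le26\Lambda/\psi'(\Phi)\le\gamma+\operatorname{dist}(\Phi,\mathcal I).$$
If $m\ge m_0$, then (11) bounds the last distance by $r^*/4$. ∎

*Proof of Theorem 4.* If $\sigma=0$, both variables are constant. Otherwise apply Lemma 8 with
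$$J=u(0)-u,\quad\Lambda=7\sigma,\quad\gamma=\eta\sigma/2,\quad\theta m_0=(1+\eta)\sigma.$$
By (8), $J$ is a cost and the derivative of $J(tQ)$ at $1$ is at most $m/2\le\Lambda$. If $m\ge m_0$, then (11) gives $\theta m\le\sigma+\gamma$, a contradiction. So $m<m_0$. Finally, (12) with $Q'=0$ gives $\overline{H(X_i/V)}\le J(Q)=O(\sigma\log(1/\eta))$. ∎

*Proof of Theorem 1(a).* Take $p$ from Corollary 6 with $\tau=\eta$. If $\dim p\le d$, let $V$ be the direction space of its support. Otherwise take $V$ from Theorem 4 with parameter $\eta/3$. In both cases apply (3). ∎

## 5. Proof of Theorem 1(b): first case

For bounded $d$, the statement follows from [GT]. So assume that $d$ is large in terms of $\varepsilon$, and put
$$\lambda=\log d,\qquad s=d\lambda^{-30}.$$
We need $V$ with $\dim V\le d+\varepsilon$ and $\log|A/V|=O_\varepsilon(d\log\lambda)$. In this section we assume:

> Some subspace $U$ has $\dim U\le d-s$ and $\log|A/U|\le d\lambda^{100}$.

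We will use $U$ to build Freiman homomorphisms with few values. They remove the excess dimensions cheaply.

**Step 1: a flat minimiser.** Let $\tau=\lambda^{-140}$. Corollary 6 gives $p$ with $\max p\le e^{\ell_0}/|A|$, where $d\le\ell_0=O(d\log\lambda)$. If $\dim p\le d$, we are done by (3). So assume $\sigma(p)\le\theta d+\tau\ell_0$.

Minimise $\sigma(p_1,p_2)+\tau\bar\ell$ over pairs of laws on $A$ with $\max p_i\le e^{25\ell_0}/|A|$. The minimum is at most $\theta d+2\tau\ell_0$. If $\bar\ell\ge3\ell_0$, then $\sigma(p_1,p_2)\le(1-\tau)\theta d$. Theorem 4 with $\eta=\tau$, together with (3), then finishes the proof. So assume $\ell(p_i)\le6\ell_0$ for both $i$.

If $p_1=(1-t)p'+tp''$ for laws $p',p''$ on $A$, concavity of entropy gives
$$H(p'*p_2)\le H(p_1*p_2)+t(\log K+\ell(p_2)).\tag{13}$$
We claim that $\max p_i\le e^{21\ell_0}/|A|$. Suppose this fails for $p_1$, and let $p''$ be $p_1$ conditioned on the points where it fails. For small $t$, the corresponding $p'$ is admissible. At $t=0$,
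$$\tfrac d{dt}H(p')=H(p_1)+\mathbb E_{p''}\log p_1\ge15\ell_0.$$
The error in (13) is at most $7t\ell_0$. So replacing $p_1$ by $p'$ decreases the objective, a contradiction.

**Step 2: slow growth of sums.** This step adapts [Ra]. Translate so that $0\in A$, and let $\|\cdot\|$ be the word length with respect to $A-A$. On the group generated by $A$, let $S_0$ have law proportional to $K^{-4\|x\|}$.

The Plünnecke–Ruzsa inequality gives $|kA-kA|\le K^{2k}|A|$. So the normalising constant lies between $K^{-4}|A|$ and $2|A|$, and $\mathbb E\|S_0\|=O(1)$. Thus $H(S_0)\ge\log|A|-O(d)$. By Gibbs' inequality, $H(Y)\le\log|A|+O(d)$ whenever $\mathbb E\|Y\|=O(1)$.

Let $S_k^i$ be the sum of a copy of $S_0$ and $k$ samples from $p_i$, all independent. Put
$$g_k=\overline{H(S_k^i)}-H(S_0),\qquad\sigma_k=\sigma(S_k^1,S_k^2).$$
Then $g_1,\sigma_0=O(d)$.

The probabilities of $S_{k-1}^i$ change by a factor of at most $K^4$ under shifts in $A-A$. So the law of the $k$th sample given $S_k^i$ is at most $K^4p_i$, and is admissible by Step 1. On average, this conditioning increases $\bar\ell$ by $g_k-g_{k-1}$. Apply (2) to the pairs ($k$th sample, $S^i_{k-1}$), with $\pi$ the addition map. By minimality,
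$$\sigma_k\le\sigma_{k-1}+\tau(g_k-g_{k-1}),\qquad\text{so}\qquad\sigma_k\le O(d)+\tau g_k.$$
The Kaimanovich–Vershik inequality states that $H(X+Y+Z)\le H(X+Z)+H(Y+Z)-H(Z)$ for independent variables. Apply it to two copies of $S_k^1$ and one of $S_k^2$, and symmetrically. This gives
$$g_{2k}\le g_k+2\sigma_k\le(1+2\tau)g_k+O(d).$$
Hence $g_N=O(d\lambda)$ for $N=\lceil d^2\rceil$.

Let $Z_1,\dots,Z_N$ be independent samples from $p_i/U$. Conditional entropy within cosets of $U$ does not decrease when independent variables are added. Therefore
$$H(Z_1+\dots+Z_N)\le H(S_N^i)-\big(H(p_i)-H(p_i/U)\big)=O(d\lambda^{100}).\tag{14}$$

**Step 3: few generators.** Scan $Z_1,\dots,Z_N$, selecting each one that is not a $\{0,\pm1\}$-combination of those already selected. The $k$ selected elements have distinct subset sums. With independent fair bits $\delta_j$,
$$\mathbb Ek\cdot\log2\le H\Big(\sum\delta_jZ_j\Big)\le\log(N+1)+H\Big(\sum Z_j\Big).$$
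Let $\alpha$ be the probability that a fresh sample is not a $\{0,\pm1\}$-combination of the selected elements. Then $N\,\mathbb E\alpha\le\mathbb Ek$. By (14), some outcome has $k+N\alpha=O(d\lambda^{100})$.

Doing this for both $i$ gives $z_1,\dots,z_k\in\mathbb R^n/U$ and $A'\subset A$ with
$$k=O(d\lambda^{100}),\qquad p_i(A')\ge1-O(\lambda^{100}/d),$$
such that each $x\in A'$ satisfies $x/U=\sum_jc_j(x)z_j$ for some chosen $c(x)\in\{0,\pm1\}^k$.

Let $p_i'$ be $p_i$ conditioned on $A'$. Then $\ell(p_i')=O(\ell_0)$ and $\ell(p_i)\ge p_i(A')\ell(p_i')-\log2$. Together with (13), this gives
$$\sigma(p_1',p_2')\le\sigma(p_1,p_2)+O(\lambda^{101})\le\theta d+3\tau\ell_0.$$

**Step 4: cheap coordinates.** Let $R\subset\mathbb R^k$ be spanned by the vectors $c(x_1)+c(x_2)-c(x_3)-c(x_4)$ with $x_1+x_2=x_3+x_4$ in $A'$. The lattices $R\cap\mathbb Z^k$ and $R^\perp\cap\mathbb Z^k$ have the same determinant, which is at most $(4\sqrt k)^k$ by Hadamard's inequality. By Minkowski's second theorem, $R^\perp$ has a basis of integer vectors $w_j$ with $\prod|w_j|\le(4k)^k$.

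The functions $f_j(x)=\langle w_j,c(x)\rangle$ are Freiman homomorphisms on $A'$, and
$$\sum_j\log|f_j(A')|\le\sum_j\log(3\sqrt k\,|w_j|)\le d\lambda^{102}.$$
Call $j$ *light* if $\log|f_j(A')|\le\lambda^{132}$. At most $s$ indices are not light.

The map $c\mapsto\sum c_jz_j$ vanishes on $R$. So $x/U=Tf(x)$ for some linear map $T$. Thus $x\mapsto(x,f(x))$ is a Freiman isomorphism from $A'$ onto a subset of
$$\mathcal E=\{(x,y):x/U=Ty\}.$$
The subspace of $\mathcal E$ on which all light coordinates vanish has dimension at most $\dim U+s\le d$.

Apply Theorem 4 in $\mathcal E$ to the lifts of $p_1',p_2'$, with $\eta=\tau$. We get $V\subset\mathcal E$ of dimension at most $d+O(\tau\ell_0)$, modulo which the lifts have entropy $O(d\log\lambda)$. While $\dim V>d$, intersect $V$ with the kernel of a light coordinate that does not vanish on it. In total, this increases the quotient entropies by $O(\tau\ell_0\lambda^{132})=O(d)$. Project $V$ to $\mathbb R^n$ and apply (3). This settles the first case.

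## 6. Proof of Theorem 1(b): second case

We now assume:

> Every subspace $U$ with $\log|A/U|\le d\lambda^{100}$ has $\dim U>d-s$.

We will localise repeatedly. This loses much entropy, but very little of it in the quotients that matter.

All laws $p_1,p_2$ on $A$ satisfy
$$\sigma(p_1,p_2)\ge\theta d-s-\lambda^{-90}\bar\ell.\tag{15}$$
This is trivial if $\sigma\ge\theta d$ or $\bar\ell\ge d\lambda^{90}$. Otherwise it follows from Theorem 4 with $\eta=s/d$, from (3), and from our assumption.

Let $\mathcal U$ be the set of subspaces $U$ with $\log|A/U|\le d\lambda^{40}$. Call $p$ *tight* if $\sigma(p)\le\theta d+\lambda s$ and $\ell(p)\le d\lambda^{36}$. The notation of §4 now refers to two independent copies of $X\sim p$.

**Lemma 9.** Suppose that $p$ is tight and $I(X;O_Q)\le d\lambda^{36}$. Let $p_1,p_2$ be independent copies of the posterior law of $X$ given $O_Q$. Then

(i) $I(X/U;O_{2Q})-I(X/U;O_Q)\le2\lambda s$ for all $U\in\mathcal U$;

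(ii) $\mathbb E\max_{U\in\mathcal U}|H(p_1/U)-H(p_2/U)|\le4\lambda s$.

*Proof.* Let $g_U$ be $\sigma(p_1,p_2)$ minus the last term of (2), for the quotient by $U$. Applying (15) to the fibres gives
$$g_U\le\sigma(p_1,p_2)-\theta d+s+\lambda^{-90}(\bar\ell+d\lambda^{40}).$$
By (10), $\mathbb E\max_Ug_U\le2\lambda s$. Now (1) and (2) give (ii).

Let $O_1,O_2$ be the two outputs. The chain rule and symmetry give
$$\mathbb Eg_U=I(X_1/U;S\mid O_1,O_2)=I(X_1/U;S,O_2\mid O_1).$$
From $S$ and $O_2$ one can compute $LX_1-G_2$, which is a second observation of $X_1$ with independent noise. This gives (i). ∎

**Lemma 10.** Let $p$ be any law on $A$ and $Q$ any channel. Let $p'$ be the posterior given $O_Q$, and let $r=r(Q)$.

(i) $\log\mathcal K(p)\ge2\theta m-\frac32r$.

(ii) There are non-negative functions $R_1,R_2,W$ of the output, with $\mathbb ER_t\le\mathcal K(p)$ and $\mathbb EW=r$, such that
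$$\mathcal K(p')\le R_1,\qquad\sigma(p')\le\log R_2-\theta m+W/2.$$

*Proof.* (i) Let $X,Y\sim p$ be conditionally independent given a common output $O=(\Omega,o)$ of $Q/4$. Write $o=\frac12LX+G=\frac12LY+G'$, and set
$$Z=\tfrac12L(X+Y)+G=LY+G'.$$
Then $(\Omega,Z)$ is the output of $Q$ on $Y$. With $h$ denoting differential entropy,
$$I(X+Y;Z|\Omega)\ge h(Z|\Omega)-h(G)=I(Y;Z|\Omega).$$
Also $H(X+Y|Z,\Omega)\ge H(X|Y,O)=u(Q/4)$. Since $X+Y$ determines $\Omega$, we obtain $H(X+Y)\ge H(p)+u(Q/4)-u(Q)$. Now use (4) and (9).

(ii) Let $\varphi_t$ be the Gaussian density on $V$ with covariance $I/t$. For the output $(\omega,o)$, where $\omega$ is a coset of $V$, put
$$R_t=\frac{\sum_{z\in\omega}h_p(z)\varphi_t(o-Lz)}{\sum_{x\in\omega}p(x)\varphi_1(o-Lx)},\qquad W=|o-L\,\mathbb E_{p'}X|^2.$$
The denominator is the density of the output, so $\mathbb ER_t\le\mathcal K(p)$. We saw in §4 that $\mathbb EW=r$. Log-concavity of $\varphi_1$ gives $\mathcal K(p')\le R_1$.

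Let $Z$ be the midpoint of independent $X,Y\sim p'$. Gibbs' inequality with the weights in $R_2$ gives
$$H(Z)-H(X)\le\log R_2-\theta m+\mathbb E|o-LZ|^2-\tfrac12\mathbb E|o-LX|^2.$$
The last two terms sum to $W/2$. ∎

**The starting law.** Apply Proposition 5 with $(1+\gamma)^2=2^{\varepsilon/4}$ and $e^{-T}=s/d$. On its likely event, (3) and (15) give $\dim p>d-s$ and $\sigma(p)\ge\theta d-2s$. So
$$\xi=\sigma(p)+\theta\dim p-2\theta d+3s$$
is non-negative on that event. Elsewhere $\xi\ge-d$. Hence the integral of $\xi$ over the likely event is $O_\varepsilon(s)$. By Markov's inequality, some outcome $\nu_0$ has
$$\mathcal K(\nu_0)\le2^{\varepsilon/4}K,\qquad\sigma(\nu_0)\le\theta d+\lambda s,\qquad\ell(\nu_0)=O_\varepsilon(d\log\lambda).$$

**The cost.** For $X\sim p$ define
$$J(Q)=\tfrac12\lambda^{-30}I(X;O_Q)+\tfrac12\max_{U\in\mathcal U}\int_1^2I(X/U;O_{tQ})\frac{dt}t.$$
The maximum involves only finitely many partitions of $A$. An extra observation reveals no more about $X/U$ than about $X$. So (8) and the monotonicity of $C$ show that $J$ is a cost. Note that $I(X/U;O_Q)\le3J(Q)$ for all $U\in\mathcal U$.

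**The iteration.** Put $\Delta_j=2^{-j}\lambda s$. Suppose that $\Delta_j\ge\lambda$, so that $j\le2\lambda$, and that we have a law $\nu_j$ with the following properties.

1. $\mathcal K(\nu_j)\le(1+\lambda^{-2})^j2^{\varepsilon/4}K$, $\ \sigma(\nu_j)\le\theta d+\Delta_j$, and $\ell(\nu_j)\le(j+1)d\lambda^{34}$.
2. $H(\nu_0/U)-H(\nu_j/U)\le16d+jd/\lambda$ for all $U\in\mathcal U$.
3. If $j\ge1$, some channel $Q'$ has $J(Q')+12\Phi(Q')\le12bd+d\lambda^{-2}$, both functions being computed for $\nu_j$.

These hold for $j=0$. They imply that $\nu_j$ is tight and that
$$\log\mathcal K(\nu_j)\le2\theta d+\theta\varepsilon.\tag{16}$$

Apply Lemma 8 to $\nu_j$ with $m_0=d+\varepsilon$, $\gamma=\Delta_j\lambda^{-12}$ and $\Lambda=2\lambda s$. The error term in (12) is $O(d\lambda^{-17})$. Comparison with the trivial channel gives
$$J(Q)\le5d,\qquad I(X;O_Q)\le10d\lambda^{30}.$$
By (3), the subspace $V$ of $Q$ lies in $\mathcal U$.

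If $m<d+\varepsilon$, we are done. Indeed, $H(\nu_j/V)=I(X/V;O_Q)\le15d$. Property 2 then gives $H(\nu_0/V)=O(d)$, and we apply (3) to $\nu_0$.

So suppose $m\ge d+\varepsilon$. By Lemma 9(i), the right derivative of $J(tQ)$ at $1$ is at most $\lambda^{-30}m/4+\lambda s\le\Lambda$. Hence $r\le r^*\le2\gamma$. If $\Delta_j<2\lambda$, then $r=o(1)$, and Lemma 10(i) contradicts (16). Thus $\Delta_j\ge2\lambda$. Also (11) gives $\Phi(Q)\ge bd-\gamma$. By (12) and property 3,
$$J(Q)\le2d\lambda^{-2}\qquad\text{if }j\ge1.\tag{17}$$

We now construct $\nu_{j+1}$. Put $Q_0=\lambda^{-6}Q$ and $Q'=Q-Q_0$. Let $p'$ be the posterior given $O_{Q_0}$, and write $r',I',J',\Phi'$ for quantities computed with the input law $p'$. Take $R_1,R_2,W$ from Lemma 10(ii) for $Q_0$. Consider the following six non-negative random variables.

| Variable | Bound on its mean | Reason |
|---|---|---|
| $R_2$ | $\mathcal K(\nu_j)$ | Lemma 10 |
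| $W$ | $2\lambda^{-6}\Delta_j$ | $r(Q_0)\le\lambda^6r$ |
| $D_{\rm KL}(p'\Vert\nu_j)$ | $10d\lambda^{30}$ | the mean is $I(X;O_{Q_0})$ |
| $\max_{U\in\mathcal U}\big(H(X/U\mid O_{Q_0})-H(p'/U)\big)$ | $4\lambda s$ | Lemma 9(ii) |
| $r'(Q')$ | $O(d\lambda^{-6})$ | the mean is $m-(1-\lambda^{-6})(m-r)$ |
| $I'(X;O_{\lambda^{-12}Q'})$ | $O(d\lambda^{-6})$ | by (9), the mean is at most $\frac m2\log(1+\lambda^{-6})$ |

The event $R_1\le(1+\lambda^{-2})\mathcal K(\nu_j)$ has probability at least $\lambda^{-2}/2>6\lambda^{-3}$. So we can choose an outcome in it for which all six variables are at most $\lambda^3$ times the stated bounds. Let $\nu_{j+1}=p'$.

*Property 1.* The bound on $\mathcal K(p')$ follows from Lemma 10(ii). The same lemma and (16) give
$$\sigma(p')\le\theta d+3\log\lambda+\lambda^{-3}\Delta_j\le\theta d+\Delta_{j+1}.$$
By (5),
$$\ell(p')\le D_{\rm KL}(p'\Vert\nu_j)+\log(|A|\max\nu_j)\le\ell(\nu_j)+d\lambda^{34}.$$

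*Property 2.* For $U\in\mathcal U$, the fourth row gives
$$H(\nu_j/U)-H(p'/U)\le3J(Q)+4\lambda^4s.$$
This is at most $16d$ if $j=0$. If $j\ge1$, it is at most $d/\lambda$ by (17).

*Property 3.* By (11) and the fifth row,
$$\Phi'(Q')\le\sigma(p')-am+r'(Q')/4\le bd+O(d\lambda^{-3}).$$
By (9) and the last row, $I'(X;O_{2Q'})=O(d\log\lambda)$. Since $p'$ is tight, we may sum Lemma 9(i) over the channels $2^{-i}Q'$ with $0\le i\le\lceil12\log_2\lambda\rceil$. For $U\in\mathcal U$ this gives
$$I'(X/U;O_{2Q'})\le O(d\lambda^{-3})+O(s\lambda\log\lambda).$$
Hence $J'(Q')=O(d\lambda^{-3})$, and property 3 follows.

Each step halves $\Delta_j$, and we showed that $\Delta_j\ge2\lambda$ whenever $m\ge d+\varepsilon$. So the case $m<d+\varepsilon$ eventually occurs. This proves Theorem 1(b). ∎

## 7. Proof of Theorem 2

Let $\omega_j$ be the volume of the unit ball in $\mathbb R^j$. We use Siegel's mean value theorem and the following two results.

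* **Thunder's formula** ([Th]; see also [Ki]). For $1\le k<n$, the expected number of primitive rank-$k$ sublattices of determinant at most $h$ in a Haar-random unimodular lattice in $\mathbb R^n$ is
$$\frac{h^n}n\binom nk\prod_{i=1}^k\frac{\omega_{n-i+1}\,\zeta(i)}{\omega_i\,\zeta(n-i+1)},\qquad\text{where }\zeta(1):=1.$$
* **The reverse Minkowski theorem** [RS]. If all sublattices of a lattice in $\mathbb R^n$ have determinant at least $1$, then it has at most $\frac32\exp(100\pi(\log n+2)^2R^2)$ points of norm at most $R$.

Take $n=\lceil(1+3\eta)d\rceil$. Then $(1-4\eta)n\le d$ and $(1-\eta)n\ge(1+\eta)d$. Let $B_t$ be the centred ball of volume $t^n$. Its diameter is at most $t\sqrt n$.

**The lattice.** Put $\beta=n^{\eta/4}/4\ge(\log d)^2/4$. We have $\omega_{l+j}\le\omega_l\omega_j$. For $l\ge\eta n$ we also have $\omega_l\le(18/l)^{l/2}\le n^{-\eta n/4}$. So for $k\le(1-\eta)n$ and $h=\beta^k$, Thunder's expectation is at most
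$$3\cdot2^n\beta^{kn}\omega_{n-k}^k\le3\cdot2^n4^{-kn}.$$
By Siegel's theorem, the expected number of non-zero lattice points in $B_{1/2}$ is $2^{-n}$. So there is a unimodular lattice $\mathcal L$ with $\mathcal L\cap B_{1/2}=\{0\}$, in which every sublattice of rank $k\le(1-\eta)n$ has determinant at least $\beta^k$.

**The set.** Put $\rho^2=1/(128\eta)$ and $\rho_1^2=\rho^2-1/16=(1-8\eta)\rho^2$. For $y$ uniform in $\mathbb R^n/\mathcal L$, let
$$A=(y+\mathcal L)\cap B_\rho,\qquad A_1=(2y+\mathcal L)\cap B_{2\rho_1}.$$
Their expected sizes are $\rho^n$ and $(2\rho_1)^n$. So we can fix $y$ with
$$|A|\ge\tfrac12\rho^n\big(1+|A_1|/(2\rho_1)^n\big).$$
For distinct $x,x'\in A$ we have $(x-x')/2\notin B_{1/4}$. The parallelogram law then gives $x+x'\in A_1$. Therefore
$$\frac{|A+A|}{|A|}\le1+2\cdot2^n(1-8\eta)^{n/2}<2^{(1-4\eta)n}\le2^d.$$

**Its sections.** Let $\dim V\le(1+\eta)d$. Apply the reverse Minkowski theorem to $\beta^{-1}(\mathcal L\cap V)$, with $R=\rho\sqrt n/\beta$. Since $\rho^2\le\log d$, each coset of $V$ contains at most $e^{O(d/\log d)}$ points of $A$. As $|A|\ge\frac12(128\eta)^{-d/2}$, this is at most $(200\eta)^{d/2}|A|$. An affine map carries $y+\mathcal L$ onto $\mathbb Z^n$. ∎

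## 8. Proof of Corollary 3

(a) By Freiman's theorem [TV, Chapters 3 and 5], $A$ lies in a $2$-proper GAP of rank $n=O_d(1)$ and size $O_d(|A|)$. Lift $A$ to the corresponding box $B\subset\mathbb Z^n$; this preserves $|A+A|$. Apply Theorem 1(b) with parameters $d+\log_2(2-\varepsilon)$ and $\varepsilon/2$, whose sum is less than $d+1$.

The lift is then covered by $(\log d)^{O_\varepsilon(d)}$ translates of $(B-B)\cap V$, where $\dim V\le d$. By the discrete John theorem [TV, Lemma 3.36], this set lies in a GAP of rank at most $d$ and size $O_d(|A|)$. The image of that GAP in the original group lies in a proper GAP with the same bounds [TV, Theorem 3.40].

(b) Take $A_0\subset\mathbb Z^n$ from Theorem 2 with $\eta=8\log\log d/\log d$. Let $A$ be its image under $x\mapsto\sum x_iq^i$, where the integer $q$ is large in terms of $A_0$, $d$ and $M$. This map is a Freiman isomorphism on $A_0$.

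Let $P=x_0+\phi(C\cap\mathbb Z^d)$ meet $A$ and have size at most $M|A|$. Choose $S\subset C\cap\mathbb Z^d$ with one preimage of each point of $A\cap P$.

Doignon's theorem [Do] says that finitely many convex sets in $\mathbb R^d$ share an integer point if every $2^d$ of them do. Apply it to the convex hulls of the subsets of $S$ with more than $(1-2^{-d})|S|$ elements. Let $F$ be the face of $\operatorname{conv}S$ that has the resulting integer point in its relative interior. That point is not in $\operatorname{conv}(S\setminus F)$, so $|S\cap F|\ge2^{-d}|S|$.

Pikhurko [Pi] proved that a lattice polytope $F$ with a relative interior lattice point has one, $z$, with $z-F\subset c_d(F-z)$, where $c_d\ge1$ depends only on $d$. Put $B=(F-z)\cap(z-F)$. Then $F-z\subset c_dB$ and $z+B\subset C$. For $R\ge1$, the body $RB$ is covered by $O(R)^d$ translates of $B/2$. Hence
$$|\phi(RB\cap\mathbb Z^d)|\le O(R)^d|P|.$$

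By pigeonhole, the images under $\phi$ of any $d+1$ differences of points of $S\cap F$ satisfy a non-trivial integer relation with coefficients $O_d(M|A_0|)$. Since $q$ is large, the corresponding differences in $A_0$ satisfy the same relation. So the corresponding points of $A_0$ lie in an affine subspace of dimension at most $d$. By Theorem 2,
$$|A\cap P|\le2^d(200\eta)^{d/2}|A|=(\log d)^{-(1/2-o(1))d}|A|.\qquad∎$$

## References

[Do] J.-P. Doignon, Convexity in cristallographical lattices, *J. Geom.* 3 (1973).

[El] R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, *Geom. Funct. Anal.* 23 (2013).

[EM] R. Eldan and D. Mikulincer, Stability of the Shannon–Stam inequality via the Föllmer process, *Probab. Theory Related Fields* 177 (2020).

[GGMT] W. T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of Marton, *Ann. of Math.* 201 (2025).

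[GSV] D. Guo, S. Shamai and S. Verdú, Mutual information and minimum mean-square error in Gaussian channels, *IEEE Trans. Inform. Theory* 51 (2005).

[GT] B. Green and T. Tao, Compressions, convex geometry and the Freiman–Bilu theorem, *Q. J. Math.* 57 (2006).

[HK] P. van Hintum and P. Keevash, Locality in sumsets, arXiv:2304.01189.

[Ki] S. Kim, Mean value formulas on sublattices and flags of the random lattice, arXiv:2005.10874.

[LR] S. Lovett and O. Regev, A counterexample to a strong variant of the polynomial Freiman–Ruzsa conjecture in Euclidean space, *Discrete Anal.* (2017).

[Pi] O. Pikhurko, Lattice points in lattice polytopes, *Mathematika* 48 (2001).

[QS] Quantitative stability for Tao's entropy power inequality in $\mathbb Z^d$, arXiv:2612.09028.

[Ra] R. Raghavan, Improved bounds for the Freiman–Ruzsa theorem, arXiv:2512.11217.

[RS] O. Regev and N. Stephens-Davidowitz, A reverse Minkowski theorem, *Ann. of Math.* 199 (2024).

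[Ta] T. Tao, Sumset and inverse sumset theory for Shannon entropy, *Combin. Probab. Comput.* 19 (2010).

[Th] J. L. Thunder, Higher-dimensional analogs of Hermite's constant, *Michigan Math. J.* 45 (1998).

[TV] T. Tao and V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.
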